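\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title[Weighted threshold functions]{Weighted threshold functions:
lattice paths, secret sharing and monotone depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give each of $n$ parties a nonnegative weight, and call a set of
parties authorized if its weight reaches a fixed threshold. We show
that the authorized sets are described by connectivity in an
undirected graph of polynomial size whose vertices are lattice points
and whose edges are opened by the bases of lattice path matroids. We
deduce that every such structure has a perfect linear secret sharing
scheme with shares of polynomial size: $O(n^7\log n)$ bits suffice for
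a one-bit secret, whatever the weights are. This settles a problem
left open by Beimel and Weinreb, whose scheme has shares of size
$n^{O(\log n)}$. We show that the corresponding Boolean functions have
monotone switching networks of polynomial size. By studying where two
lattice paths separate, we also lower the upper bound on their
monotone depth from $O(\log^2n)$ to $O(\log n\log\log n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper treats a problem in cryptography.
A dealer wants to distribute a secret among $n$ parties, each of which
has a weight, so that a set of parties can recover the secret if its
weight reaches a threshold and learns nothing otherwise. The problem
is whether this can always be done with shares whose size is
polynomial in $n$. We prove that it can. The scheme is linear and
explicit, and it uses no computational assumption.

Weights already appear in Shamir's paper~\cite{shamir}, where a party
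of weight $w$ receives $w$ shares of an unweighted scheme. Since the
weights may have to be exponential in $n$, this is not efficient in
general. Beimel and Weinreb~\cite{bw} showed that weighted threshold
functions have monotone circuits of polynomial size, logarithmic depth
and unbounded fan-in. This gives depth $O(\log^2n)$ with fan-in two
and, by~\cite{bl}, shares of size $n^{O(\log n)}$. To our knowledge
these have remained the best general bounds. Smaller shares have been
obtained by assuming that the parties are computationally
bounded~\cite{bw}, by leaving a gap between the weights that recover
the secret and those that learn nothing~\cite{bhs,garg}, and by
replacing the structure with an approximation to it~\cite{fg}. The
weighted structures whose shares can be as short as the secret were
determined in~\cite{btw}. They belong to the ideal hierarchical
structures of~\cite{fp}, which Mo~\cite{mo} described in terms of
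lattice path matroids. Our results apply to all weighted structures.

Our construction resembles one of Bonin, de Mier and Noy~\cite{bmn}. They read
a subset of an ordered set as a lattice path, so that the paths in a
region become the bases of a matroid, and they extract information
from the contacts of a path with the boundary of the region. We split
the weights into coins and read the coins of a set of parties as a
lattice path. Splitting weights into digits and following a bounded
carry is also the starting point of~\cite{bw}. By itself this leads to
reachability in a directed graph, for which linear schemes can require
shares of size $n^{\Omega(\log n)}$~\cite{pr}. The new point is that
the height of the lattice path removes the need for directions. The
path of an unauthorized set bounds a region that contains every edge
the set can use, and every such edge that is connected to the origin
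begins at a contact with the bounding path.

The facts we need about secret sharing, monotone circuits and lattice
paths are collected in Section~\ref{sec:back}. In
Section~\ref{sec:network} we define the lattice path network of a
weighted structure and prove that undirected connectivity in it
characterizes the authorized sets (Theorem~\ref{thm:network}).

The next three sections draw consequences. Section~\ref{sec:scheme}
contains the main result, the scheme with polynomial shares
(Theorem~\ref{thm:scheme} and Corollary~\ref{cor:main}).
Section~\ref{sec:switch} gives monotone switching networks of
polynomial size (Theorem~\ref{thm:switch}). In Section~\ref{sec:depth}
we obtain monotone circuits of depth $O(\log n\log\log n)$
(Theorem~\ref{thm:depth}), and hence monotone formulas of size
$n^{O(\log\log n)}$; we do not decide whether there are monotone
formulas of polynomial size. The last section records an application
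to secure computation.

We write $[n]$ for $\{1,\dots,n\}$ and $[a,b]$ for the set of integers
from $a$ to $b$. Logarithms are to base $2$. A Boolean function of $n$
variables is regarded as a function of a subset of $[n]$.

\section{Background}\label{sec:back}

This section fixes terminology and states the known results that we
use. More on secret sharing can be found in the survey~\cite{survey}.

\begin{dfn}
Let $w_1,\dots,w_n$ be nonnegative real numbers, let
$w(X)=\sum_{i\in X}w_i$, and let $0<T\le w([n])$. A set
$X\subseteq[n]$ is \emph{authorized} if $w(X)\ge T$ and
\emph{unauthorized} otherwise. The family of authorized sets is a
\emph{weighted threshold structure}, and its indicator function is a
\emph{weighted threshold function}.
\end{dfn}

The first lemma is classical (see~\cite{muroga}); we include its short
proof.

\begin{lemma}\label{lem:weights}
Every weighted threshold structure on $[n]$ can be defined by an
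integer threshold and nonnegative integer weights smaller than
$(n+2)^n$.
\end{lemma}

\begin{proof}
Consider the inequalities $w_i\ge0$, $T\ge0$, $w(X)-T\ge0$ for $X$
authorized, and $w(Y)-T\le-1$ for $Y$ unauthorized. A multiple of the
given weights and threshold satisfies them. The polyhedron they define
contains no line, so it has a vertex. This vertex is the unique
solution of $n+1$ equations whose coefficients and right-hand sides
lie in $\{0,1,-1\}$. Multiply it by the absolute value of the
determinant of that system. By Cramer's rule and Hadamard's
inequality, we get an integer solution with entries at most
$(n+1)^{(n+1)/2}$, which is less than $(n+2)^n$.
\end{proof}

\begin{dfn}
A \emph{linear secret sharing scheme} over a finite field $\F$ is a
linear map that takes a secret $\sigma\in\F$ and a vector of
independent uniformly random elements of $\F$, and assigns to each
party a vector over $\F$, its \emph{share}. It \emph{realizes} a
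structure if
\begin{itemize}
\item[(S1)] the shares of every authorized set determine $\sigma$, and
\item[(S2)] the joint distribution of the shares of every unauthorized
set does not depend on $\sigma$.
\end{itemize}
\end{dfn}

Such schemes are equivalent to monotone span programs~\cite{span}. To
prove (S2) for a set $Y$, it is enough to find one value of the random
vector for which, with the secret $1$, all the shares of $Y$ are zero.
Indeed, adding a multiple of this value permutes the possible random
vectors, and it allows the secret to be changed by any amount without
changing the shares of $Y$.

A \emph{monotone circuit} is built from the variables using AND and OR
gates of fan-in two. One of depth $d$ can be unfolded into a monotone
formula with at most $2^d$ leaves. We use two results about depth. The
first follows from the sorting network of Ajtai, Koml\'os and
Szemer\'edi~\cite{aks}; see also~\cite{valiant}.

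\begin{thm}\label{thm:aks}
For $1\le k\le m$, the function that tests whether at least $k$ of $m$
inputs equal $1$ has a monotone circuit of depth $O(\log m)$.
\end{thm}

The second is due to Karchmer and Wigderson~\cite{kw}.

\begin{thm}\label{thm:kw}
Let $f$ be a nonconstant monotone Boolean function. Suppose that Alice
holds a set $X$ with $f(X)=1$ and Bob holds a set $Y$ with $f(Y)=0$.
The least depth of a monotone circuit for $f$ equals the least number
of bits that a deterministic protocol must exchange, in the worst
case, for them to agree on an element of $X-Y$.
\end{thm}

We turn to lattice paths, which start at $(0,0)$ and have steps
$E=(1,0)$ and $N=(0,1)$. For $A\subseteq[m]$, let $\pi(A)$ be the path
of length $m$ whose $i$-th step is $N$ exactly when $i\in A$. The
following is Theorem~3.3 of~\cite{bmn}.

\begin{thm}\label{thm:lpm}
Let $P$ and $Q$ be paths of length $m$ with the same last point, such
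that $P$ is nowhere above $Q$. The sets $A\subseteq[m]$ for which
$\pi(A)$ ends at that point and stays between $P$ and $Q$ are the
bases of a transversal matroid $M[P,Q]$.
\end{thm}

These are the \emph{lattice path matroids}. A rectangular region gives
a uniform matroid $U_{r,m}$, and two rectangles that meet at a corner
give the direct sum of two uniform matroids. If all East steps of $P$
precede its North steps, then only $Q$ imposes a condition, and the
matroid is the \emph{generalized Catalan matroid} $M[Q]$.

\section{The lattice path network}\label{sec:network}

From now on the weights and the threshold are integers. We put
$$B=n+2$$ and fix an integer $L\ge1$ such that $w_i<B^L$ for all $i$.
By Lemma~\ref{lem:weights}, every structure has a description with
$L=n$.

Expand the weights in base $B$:
$$w_i=\sum_{j=1}^Lw_{ij}B^{L-j},\qquad 0\le w_{ij}\le B-1.$$
Give party $i$ exactly $w_{ij}$ \emph{coins} of value $B^{L-j}$. The
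coins of this value form \emph{block} $j$. Let $K_j$ be the size of
block $j$, so that $K_j\le n(n+1)$, and let $m_j=K_1+\dots+K_j$, with
$m_0=0$. Number the coins from $1$ to $m_L$, one block after another.

For $X\subseteq[n]$, let $C(X)$ be the set of coins of the parties in
$X$. Let $c_j(X)$ be the number of them in block $j$, and put
$h_j(X)=c_1(X)+\dots+c_j(X)$. We call $\pi(C(X))$ the \emph{path of}
$X$. Its height after $m_j$ steps is $h_j(X)$.

For $0\le j\le L$, let $T_j=\lceil T/B^{L-j}\rceil$. Since
$1\le T<nB^L$, we have $1\le T_0\le n$. Since
$T_{j-1}=\lceil T_j/B\rceil$, the numbers $r_j=BT_{j-1}-T_j$ lie in
$[0,B-1]$. The \emph{deficit} of $X$ after block $j$ is
$$D_j(X)=T_j-\sum_{i=1}^jc_i(X)B^{j-i}.$$
Thus $D_0(X)=T_0$, $D_L(X)=T-w(X)$, and
\begin{equation}\label{eq:deficit}
D_j(X)=B\,D_{j-1}(X)-r_j-c_j(X).
\end{equation}

\begin{lemma}\label{lem:deficit}
Let $X\subseteq[n]$ and $0\le j\le L$.
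\begin{itemize}
\item[(i)] $D_j(X)\equiv T_j-h_j(X)\pmod{n+1}$.
\item[(ii)] If $X$ is authorized, then $D_j(X)\le n$.
\item[(iii)] If $X$ is unauthorized, then $D_j(X)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $B\equiv1\pmod{n+1}$. If $D_{i-1}(X)\ge n+1$,
then equation~(\ref{eq:deficit}) gives
$$D_i(X)\ge B(n+1)-(B-1)-n(B-1)=n+1.$$
So $D_j(X)>n$ forces $D_L(X)>n$, which proves (ii). Similarly,
$D_{i-1}(X)\le0$ implies $D_i(X)\le0$. So $D_j(X)\le0$ forces
$D_L(X)\le0$, which proves (iii).
\end{proof}

By part (i), a deficit that lies in $[0,n]$ can be read off from the
height of the path. This suggests the main definition.

\begin{dfn}\label{def:network}
The \emph{lattice path network} has a \emph{node} $(j,h)$ for each
$j\in[0,L]$ and $h\in[0,m_j]$. This node represents the lattice point
of height $h$ that is $m_j$ steps from $(0,0)$. Its \emph{label}
$d(j,h)$ is the integer in $[0,n]$ congruent to $T_j-h$ modulo $n+1$.
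The node $(0,0)$ is the \emph{origin}, and the nodes with label $0$
are \emph{terminal}. For $k\in[0,K_j]$, there is an \emph{arc} with
tail $(j-1,h)$ and head $(j,h+k)$ if and only if
\begin{equation}\label{eq:arc}
d(j,h+k)=B\,d(j-1,h)-r_j-k.
\end{equation}
\end{dfn}

The origin has label $T_0$ and so is not terminal. An arc is
determined by its tail and the label of its head. For each $j$ there
are at most $m_{j-1}+1\le(n+1)^2L$ possible tails, so the network has
at most $(n+1)^3L^2$ arcs.

Let $e$ be the arc from $(j-1,h)$ to $(j,h+k)$. The paths of length
$m_j$ that pass through both ends of $e$ fill two rectangles that meet
at its tail. By Theorem~\ref{thm:lpm}, they are the bases of a lattice
path matroid on $[m_j]$, namely
$$M_e=U_{h,m_{j-1}}\oplus U_{k,K_j}.$$

\begin{dfn}
The arc $e$ is \emph{open for} $X$ if $C(X)$ contains a basis of
$M_e$, that is, if
$$h_{j-1}(X)\ge h\qquad\text{and}\qquad c_j(X)\ge k.$$
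\end{dfn}

The next theorem is the basis of everything that follows.

\begin{thm}\label{thm:network}
A set $X$ is authorized if and only if the origin is joined to a
terminal node by arcs that are open for $X$, where the arcs may be
traversed in either direction.
\end{thm}

\smallskip
\noindent\textsc{Example.} Take the weights $13,9,7$ and $T=21$. Then
$B=5$, and with $L=2$ the digits are $(2,3)$, $(1,4)$ and $(1,2)$. We
have $(T_0,T_1,T_2)=(1,5,21)$ and $(r_1,r_2)=(0,4)$. For the
authorized set $\{1,2\}$, open arcs lead from $(0,0)$ through $(1,3)$
to the terminal node $(2,9)$. The unauthorized set $\{1,3\}$ has
deficits $1,2,1$. The nodes it can reach are $(0,0)$, $(1,3)$ and
$(2,8)$, which are on its path, and $(1,2)$, $(2,7)$ and $(2,6)$,
which are dead ends.

The heights cannot be ignored. With no coins of block $2$, a deficit
of $1$ after block $1$ becomes a deficit of $1$ after block $2$, and
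with one coin it becomes $0$. If nodes recorded only the block and the
deficit, then $\{1,3\}$ could make the first of these moves backwards
and the second forwards, and so reach a terminal node.
\smallskip

We prove the two directions of Theorem~\ref{thm:network} in separate
lemmas.

\begin{lemma}\label{lem:route}
If $X$ is authorized, then for some $t\in[L]$ there are nodes
$(j,\alpha_j)$, for $0\le j\le t$, such that each is joined to the
next by an arc that is open for $X$, and $(t,\alpha_t)$ is the only
terminal node among them.
\end{lemma}

\begin{proof}
Let $t$ be least such that $D_t(X)\le0$. For $j<t$, put
$\alpha_j=h_j(X)$. By Lemma~\ref{lem:deficit}, the deficit $D_j(X)$
lies in $[1,n]$ and is the label of $(j,\alpha_j)$. By
equation~(\ref{eq:deficit}), consecutive nodes among these are joined
by arcs, and these arcs are open for $X$.

Now put $k=B\,D_{t-1}(X)-r_t$ and $\alpha_t=\alpha_{t-1}+k$. We have
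$k\ge1$, and $D_t(X)\le0$ says that $k\le c_t(X)$. Modulo $n+1$,
$$T_t-\alpha_t=BT_{t-1}-\alpha_{t-1}-B\,D_{t-1}(X)
\equiv T_{t-1}-h_{t-1}(X)-D_{t-1}(X)\equiv0.$$
Hence $(t,\alpha_t)$ is terminal and equation~(\ref{eq:arc}) holds for
the last step. The resulting arc is open for $X$.
\end{proof}

For the converse, fix an unauthorized set $Y$ and let $Q$ be its path.
Define the \emph{gap} and the \emph{excess} of a node $v=(j,h)$ by
$$\gamma(v)=h_j(Y)-h,\qquad \eps(v)=d(j,h)-D_j(Y).$$
The nodes of nonnegative gap are those in the region of the
generalized Catalan matroid $M[Q]$, and the nodes of gap zero are
those on its bounding path $Q$. Lemma~\ref{lem:deficit} gives
\begin{equation}\label{eq:bound}
\eps(v)\equiv\gamma(v)\pmod{n+1}\qquad\text{and}\qquad\eps(v)\le n-1.
\end{equation}
Let an arc have tail $u=(j-1,h)$ and head $v=(j,h+k)$. Then
$\gamma(v)-\gamma(u)=c_j(Y)-k$, so the arc is open for $Y$ if and only
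if
\begin{equation}\label{eq:open}
0\le\gamma(u)\le\gamma(v).
\end{equation}
Whether or not it is open, subtracting equation~(\ref{eq:deficit})
from equation~(\ref{eq:arc}) gives
\begin{equation}\label{eq:excess}
\eps(v)=B\,\eps(u)+\gamma(v)-\gamma(u).
\end{equation}

\begin{lemma}\label{lem:contact}
Let $Y$ be unauthorized, and let $Z(Y)$ be the set of nodes $v$ with
$\eps(v)=\gamma(v)\ge0$. Then $Z(Y)$ contains the origin and no
terminal node. If an arc that is open for $Y$ has one end in $Z(Y)$,
then both its ends are in $Z(Y)$ and its tail is on the path of $Y$.
\end{lemma}

\begin{proof}
The origin has gap and excess zero. A node $(j,h)$ of $Z(Y)$ has label
at least $D_j(Y)$, so it is not terminal. Now consider an open arc
with tail $u$ and head $v$.

Assume first that $u\in Z(Y)$. By (\ref{eq:bound}), (\ref{eq:open})
and (\ref{eq:excess}),
$$n-1\ge\eps(v)=(n+1)\gamma(u)+\gamma(v)\ge(n+1)\gamma(u)\ge0.$$
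Therefore $\gamma(u)=0$ and $\eps(v)=\gamma(v)\ge0$.

Assume next that $v\in Z(Y)$. Equation~(\ref{eq:excess}) now reads
$\gamma(u)=B\,\eps(u)$. On the other hand,
$$0\le\gamma(u)\le\gamma(v)=\eps(v)\le n-1<B.$$
Therefore $\gamma(u)=\eps(u)=0$, and so $u\in Z(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
If $X$ is authorized, apply Lemma~\ref{lem:route}. If it is not, then
by Lemma~\ref{lem:contact} every node joined to the origin by open
arcs is in $Z(X)$, and no such node is terminal.
\end{proof}

\section{Secret sharing}\label{sec:scheme}

We now turn the network into a scheme. Two standard devices are
combined. The first is the scheme of Benaloh and Rudich for undirected
connectivity (see~\cite{survey}), which assigns random values to the
vertices and hands out their differences along the edges. The second
is Shamir's use of polynomials~\cite{shamir}, which we apply to the
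two uniform summands of each matroid $M_e$.

\begin{thm}\label{thm:scheme}
Consider a weighted threshold structure on $[n]$ with integer weights
smaller than $(n+2)^L$, and let $\F$ be a finite field with more than
$n(n+1)L$ elements. The structure is realized by a linear scheme over
$\F$ in which each share has at most $(n+2)^4L^3$ coordinates. Sharing
and reconstruction take time polynomial in $n$, $L$ and $\log|\F|$.
\end{thm}

\begin{proof}
Assign distinct nonzero elements $x_c$ of $\F$ to the coins $c$. A
polynomial of degree less than $0$ means the zero polynomial. To share
$\sigma$, the dealer makes the following choices independently.
\begin{itemize}
\item[(a)] Each node $v$ gets a value $\rho_v\in\F$. It is $\sigma$ at
the origin, $0$ at the terminal nodes, and uniformly random elsewhere.
\item[(b)] Each arc $e$, from $u=(j-1,h)$ to $v=(j,h+k)$, gets a
uniformly random polynomial $f_e$ of degree less than $h$ and a
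uniformly random polynomial $g_e$ of degree less than $k$.
\end{itemize}
For each such arc $e$, every party receives
$$z_e=\rho_u-\rho_v-f_e(0)-g_e(0).$$
It also receives $f_e(x_c)$ for each of its coins $c$ in blocks
$1,\dots,j-1$, and $g_e(x_c)$ for each of its coins $c$ in block $j$.

The scheme is linear. A party has at most $(n+1)L$ coins, so it
receives at most $(n+2)L$ elements for each of at most $(n+1)^3L^2$
arcs. This gives the bound on the shares.

Let $X$ be authorized. If $e$ is open for $X$, then the parties in $X$
hold at least $h$ values of $f_e$ and at least $k$ values of $g_e$. By
interpolation they find $f_e(0)$ and $g_e(0)$, and hence
$\rho_u-\rho_v$. The sum of these differences over the arcs given by
Lemma~\ref{lem:route} is $\sigma$. This proves (S1).

Let $Y$ be unauthorized. We exhibit choices, with $\sigma=1$, for
which all the shares of $Y$ vanish. Put $\rho_v=1$ for $v\in Z(Y)$ and
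$\rho_v=0$ otherwise. By Lemma~\ref{lem:contact}, this is compatible
with (a). For an arc $e$ with $\rho_u=\rho_v$, take $f_e=g_e=0$. Any
other arc $e$ has exactly one end in $Z(Y)$, so by the same lemma it
is not open for $Y$. If $h_{j-1}(Y)<h$, take $g_e=0$ and
$$f_e(x)=(\rho_u-\rho_v)\prod_c\left(1-\frac{x}{x_c}\right),$$
where $c$ runs over the coins of $Y$ in blocks $1,\dots,j-1$. This
polynomial has degree less than $h$. Otherwise $c_j(Y)<k$; then take
$f_e=0$ and define $g_e$ by the same formula, with $c$ running over
the coins of $Y$ in block $j$. In every case $z_e=0$, and the values
of $f_e$ and $g_e$ given to the parties in $Y$ are zero. This proves
(S2).

The network and the arcs of Lemma~\ref{lem:route} are found by integer
arithmetic on numbers of $O(L\log B)$ bits. The remaining work is the
evaluation and interpolation of polynomially many polynomials of
degree less than $n(n+1)L$, so the running times are as stated.
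\end{proof}

\begin{cor}\label{cor:main}
Over every finite field, every weighted threshold structure on $n\ge2$
parties is realized by a linear scheme in which each share has
$O(n^7\log n)$ coordinates. Over fields with more than $n^2(n+1)$
elements, $O(n^7)$ coordinates suffice. The implied constants are
absolute.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:weights} we may take $L=n$ in
Theorem~\ref{thm:scheme}, which gives the second assertion. An
arbitrary finite field $\F$ has an extension $\F'$ of degree
$O(\log n)$ with more than $n^2(n+1)$ elements. Use the scheme over
$\F'$, restrict the secret to $\F$, and write the random elements and
the shares in a basis of $\F'$ over $\F$.
\end{proof}

In particular, a one-bit secret can be shared with $O(n^7\log n)$ bits
per party. We have not tried to minimize the exponent.

\section{Monotone switching networks}\label{sec:switch}

A \emph{monotone switching network} is an undirected multigraph with
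two distinguished vertices, each edge of which is labelled by an
element of $[n]$. It accepts $X$ if the edges with labels in $X$
connect the distinguished vertices. Theorem~\ref{thm:network} gives
such a network except that its edges carry matroids in place of single
parties, and this difference is easy to remove.

\begin{thm}\label{thm:switch}
Every weighted threshold function of $n$ variables is computed by a
monotone switching network with $n^{O(1)}$ edges.
\end{thm}

\begin{proof}
Take the lattice path network with $L=n$. Identify all its terminal
nodes, and distinguish the resulting vertex and the origin. Contract
the arcs with $h=k=0$, which are open for every set. Since the empty
set is unauthorized, the distinguished vertices stay distinct.

The condition that one of the other arcs is open is a conjunction of
one or two unweighted threshold conditions on at most $n^2(n+1)$
coins. By Theorem~\ref{thm:aks}, it has a monotone formula of
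polynomial size, in which we replace each coin by its owner. Reading
AND as series connection and OR as parallel connection, we obtain a
two-terminal network that is connected for exactly the sets that open
the arc. Substitute this network for the arc and apply
Theorem~\ref{thm:network}.
\end{proof}

\section{Monotone depth}\label{sec:depth}

To bound the depth we use Theorem~\ref{thm:kw}. Alice and Bob each
hold a lattice path, and we shall see that it is enough for them to
find either a place where the paths separate or a stretch on which
Alice's path rises more than Bob's.

Given integers $\gamma_0,\dots,\gamma_\ell$, call a pair $(i,j)$ a
\emph{descent} if $i<j$ and $\gamma_i>\gamma_j$. Call an index $j$ a
\emph{separation} if $\gamma_j=0$ and $\gamma_{j+1}\ne0$.

\begin{lemma}\label{lem:search}
Let $s\ge2$ and $1\le\ell\le2^s$. Suppose that Alice holds
$\alpha_0,\dots,\alpha_\ell$ and Bob holds $\beta_0,\dots,\beta_\ell$,
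all in $[0,2^s]$. Put $\gamma_j=\beta_j-\alpha_j$, and assume that
$\gamma_0=0$ and $\gamma_\ell\ne0$. There is a deterministic protocol
with which they agree on a descent or a separation after exchanging
$O(s\log s)$ bits.
\end{lemma}

If only separations are accepted, this is the fork problem of Grigni
and Sipser~\cite{gs}, which needs on the order of $s^2$ bits. Our
protocol is a binary search that rechecks its earlier decisions, in
the spirit of searching with unreliable comparisons~\cite{frpu}.

\begin{proof}
The players keep a common list of \emph{records}. A record is a pair
$(p,\lambda)$, where $p\in[0,\ell]$ and $\lambda$ is an integer,
possibly negative. It is \emph{true} if $|\gamma_p|<2^\lambda$ and
\emph{false} otherwise. At the start the list contains only the true
record $(\ell,s+1)$.

Suppose that $(b,\lambda)$ is on the list, $p\le b$, and
$\mu<\lambda$. To \emph{test $p$ from $\lambda$ to $\mu$}, the players
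check whether
$$\lfloor\alpha_p/2^\mu\rfloor\equiv\lfloor\beta_p/2^\mu\rfloor
\pmod{2^{\lambda-\mu+1}}.$$
This takes $\lambda-\mu+2$ bits. If the test fails, then certainly
$\gamma_p\ne0$. If it succeeds, they add the record $(p,\mu)$, with
\emph{parent} $(b,\lambda)$.

We first show that a false record leads to a descent. If
$|\gamma_p|<2^\lambda$, then the two floors above differ by at most
$2^{\lambda-\mu}$. Success then means that they are equal, so
$(p,\mu)$ is true. Consequently, if $(p,\mu)$ is false and its parent
$(b,\lambda)$ is true, then $|\gamma_p|\ge2^\lambda>|\gamma_b|$. In
that case $(0,p)$ is a descent if $\gamma_p<0$, and $(p,b)$ is a
descent if $\gamma_p>0$.

The protocol below makes $O(s)$ tests, and the players can decide
whether a record is true by exchanging $O(s)$ bits. If they find a
false record, they run a binary search on its chain of ancestors,
which ends in a true record. This gives a false record with a true
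parent, and so a descent, at a cost of $O(s\log s)$ bits. It therefore
suffices to find a descent, a separation or a false record.

A \emph{state} is a triple $(a,b,\lambda)$ with $0\le a<b\le\ell$ and
$\gamma_b\ne0$, together with a record $(b^*,\lambda)$ on the list
such that $b^*\ge b$. Its \emph{size} is
$\lceil\log(b-a)\rceil+\lambda$. For each $q\ge0$ we define a
procedure $R_q$ that turns a state $(a,b,\lambda)$ into a state
$(a',b',\lambda')$ with the following properties:
\begin{itemize}
\item[(i)] $a\le a'<b'\le b$ and $\lambda'\le\lambda$;
\item[(ii)] either $b'-a'=1$, or the size has decreased by at least
$2^q$;
\item[(iii)] if $a'>a$, then the list contains a record $(a',\mu)$
with $\mu\le\lambda-2^{q+1}$.
\end{itemize}

The procedure $R_0$ returns its input if $b-a=1$. Otherwise it tests
$p=\lfloor(a+b)/2\rfloor$ from $\lambda$ to $\lambda-2$, using the
record of the state as parent. It returns $(a,p,\lambda)$ if the test
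fails and $(p,b,\lambda)$ if it succeeds. In either case
$\lceil\log(b-a)\rceil$ decreases by at least one, and (i)--(iii)
hold.

For $q\ge1$, the procedure $R_q$ first applies $R_{q-1}$ twice,
obtaining the states $(a_1,b_1,\lambda_1)$ and $(a_2,b_2,\lambda_2)$
in turn. Then either $b_2-a_2=1$ or the size has decreased by at least
$2^q$ in all. If $a_2=a$, it returns $(a_2,b_2,\lambda_2)$.

Suppose that $a_2>a$. Apply (iii) to the second call if $a_2>a_1$, and
to the first call otherwise. Since $\lambda_1\le\lambda$, we find a
record $(a_2,\mu)$ with $\mu\le\lambda-2^q$. Now $R_q$ tests $a_2$
from $\lambda$ to $\lambda-2^{q+1}$, using the record of its input
state as parent. If the test succeeds, it returns
$(a_2,b_2,\lambda_2)$, and the new record gives (iii). If the test
fails, then $\gamma_{a_2}\ne0$, and it returns the state $(a,a_2,\mu)$
with the record $(a_2,\mu)$. Here the size has decreased by at least
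$\lambda-\mu\ge2^q$, and (iii) is vacuous.

The procedure $R_q$ makes fewer than $2^{q+1}$ tests. The number $C_q$
of bits that it uses satisfies $C_0\le4$ and
$C_q\le2C_{q-1}+2^{q+1}+2$, so $C_q=O((q+1)2^q)$.

Let $q$ be least such that $2^q\ge2s+1$. Apply $R_q$ to the state
$(0,\ell,s+1)$, whose size is at most $2s+1$. This takes $O(s)$ tests
and $O(s\log s)$ bits. Let the result be $(a,b,\lambda)$, with record
$(b^*,\lambda)$.

Assume first that $b-a=1$. If $a=0$, then $a$ is a separation. If
$a>0$, then (iii) provides a record $(a,\mu)$ with $\mu<0$. The
players check this record; either it is false, or $\gamma_a=0$ and $a$
is a separation.

Assume finally that $b-a>1$. By (ii) the size is at most $0$, so
$\lambda<0$. The players check the record $(b^*,\lambda)$. If it is
true, then $\gamma_{b^*}=0$ while $\gamma_b\ne0$. Thus $b<b^*$, and
one of $(0,b)$ and $(b,b^*)$ is a descent; exchanging $\alpha_b$ and
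$\beta_b$ shows which.
\end{proof}

\begin{thm}\label{thm:depth}
Every weighted threshold function of $n$ variables has a monotone
circuit of depth $O(\log n\log\log n)$, and hence a monotone formula
of size $n^{O(\log\log n)}$.
\end{thm}

\begin{proof}
Assume that $n\ge2$, take $L=n$, and let
$s=\lceil\log(n^2(n+1))\rceil$. By Theorem~\ref{thm:kw}, it suffices
to find an element of $X-Y$ with $O(s\log s)$ bits, when Alice holds
an authorized set $X$ and Bob holds an unauthorized set $Y$.

Alice computes the nodes $(j,\alpha_j)$, for $0\le j\le t$, given by
Lemma~\ref{lem:route}. Bob puts $\beta_j=h_j(Y)$. Let
$\gamma_j=\beta_j-\alpha_j$ and $\eps_j$ be the gap and the excess of
$(j,\alpha_j)$ with respect to $Y$. By equation~(\ref{eq:excess}),
\begin{equation}\label{eq:along}
\eps_j=B\,\eps_{j-1}+\gamma_j-\gamma_{j-1}\qquad(1\le j\le t).
\end{equation}

It is enough to find a descent $(i,j)$. Indeed, Alice then sends
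$k=\alpha_j-\alpha_i$. Since her arcs are open for $X$, the set $X$
has at least $k$ coins in blocks $i+1,\dots,j$, whereas $Y$ has only
$\beta_j-\beta_i<k$. By Theorem~\ref{thm:aks}, the condition of having
at least $k$ coins in these blocks has a monotone circuit of depth
$O(s)$. By Theorem~\ref{thm:kw}, the players find an element of $X-Y$
with $O(s)$ further bits.

To find a descent, Alice sends $t$, and Bob replies with the least
$m\le t$ such that $m=t$ or $D_m(Y)>n$. Note that $m\ge1$. In both
cases the label of $(m,\alpha_m)$ is smaller than $D_m(Y)$, so
$\eps_m<0$. For $j<m$, the label of $(j,\alpha_j)$ and the deficit
$D_j(Y)$ both lie in $[1,n]$. Hence the congruence in (\ref{eq:bound})
shows that
\begin{equation}\label{eq:contact}
\text{if $j<m$ and $\gamma_j=0$, then $\eps_j=0$.}
\end{equation}

The players exchange $\alpha_{m-1}$ and $\beta_{m-1}$. If
$\gamma_{m-1}=0$, then (\ref{eq:along}) and (\ref{eq:contact}) give
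$\gamma_m=\eps_m<0$, so $(m-1,m)$ is a descent. Otherwise $m\ge2$, and
they apply Lemma~\ref{lem:search} with $\ell=m-1$.

It remains to treat the case in which this produces a separation
$j\le m-2$. By (\ref{eq:along}) and (\ref{eq:contact}), we have
$\eps_{j+1}=\gamma_{j+1}\ne0$, and the players compute this number. If
it is negative, then $(j,j+1)$ is a descent. If it is positive, then
(\ref{eq:bound}) and (\ref{eq:along}) give
$$\gamma_{j+2}-\gamma_{j+1}=\eps_{j+2}-B\,\eps_{j+1}\le n-1-B<0,$$
so $(j+1,j+2)$ is a descent.
\end{proof}

The factor $\log\log n$ enters only through Lemma~\ref{lem:search}. A
protocol with $O(s)$ bits for the problem in that lemma would
therefore give monotone formulas of polynomial size for all weighted
threshold functions. We do not know whether there is one.

\section{Connections with secure computation}\label{sec:mpc}

Suppose that $n$ parties, joined by private channels, want to evaluate
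an arithmetic circuit over a finite field on their private inputs. A
\emph{passive coalition} follows the protocol but pools all that its
members see. Cramer, Damg{\aa}rd and Maurer~\cite{cdm} proved the
following. If no two unauthorized sets have union $[n]$, then any
linear scheme that realizes the structure yields a protocol that is
perfectly secure against every unauthorized passive coalition. Its
communication is polynomial in the sizes of the scheme and of the
circuit.

For the threshold $T=w([n])/2$, no two unauthorized sets have union
$[n]$. Corollary~\ref{cor:main} therefore gives our last result.

\begin{cor}
For any nonnegative weights on $n$ parties, not all zero, an
arithmetic circuit over a finite field can be evaluated with perfect
security against every passive coalition that holds less than half of
the total weight. The number of field elements exchanged is bounded by
a polynomial in $n$ and the size of the circuit, and this polynomial
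does not depend on the weights.
\end{cor}

\begin{thebibliography}{99}

\bibitem{aks} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi, Sorting in
$c\log n$ parallel steps, \emph{Combinatorica} \textbf{3} (1983),
1--19.

\bibitem{survey} A.~Beimel, Secret-sharing schemes: a survey, in:
\emph{Coding and Cryptology}, Lecture Notes in Comput. Sci. 6639,
Springer, 2011, 11--46.

\bibitem{btw} A.~Beimel, T.~Tassa, and E.~Weinreb, Characterizing
ideal weighted threshold secret sharing, \emph{SIAM J. Discrete Math.}
\textbf{22} (2008), 360--397.

\bibitem{bw} A.~Beimel and E.~Weinreb, Monotone circuits for monotone
weighted threshold functions, \emph{Inform. Process. Lett.}
\textbf{97} (2006), 12--18.

\bibitem{bl} J.~Benaloh and J.~Leichter, Generalized secret sharing
and monotone functions, in: \emph{CRYPTO '88}, Lecture Notes in
Comput. Sci. 403, Springer, 1990, 27--35.

\bibitem{bhs} F.~Benhamouda, S.~Halevi, and L.~Stambler, Weighted
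secret sharing from wiretap channels, in: \emph{4th Conference on
Information-Theoretic Cryptography}, 2023.

\bibitem{bmn} J.~E.~Bonin, A.~de~Mier, and M.~Noy, Lattice path
matroids: enumerative aspects and Tutte polynomials, \emph{J. Combin.
Theory Ser. A} \textbf{104} (2003), 63--94; arXiv:math/0211188.

\bibitem{cdm} R.~Cramer, I.~Damg{\aa}rd, and U.~Maurer, General secure
multi-party computation from any linear secret-sharing scheme, in:
\emph{EUROCRYPT 2000}, Lecture Notes in Comput. Sci. 1807, Springer,
2000, 316--334.

\bibitem{fg} O.~Farr\`as and M.~Guiot, Reducing the share size of
weighted threshold secret sharing schemes via Chow parameters
approximation, in: \emph{Theory of Cryptography Conference}, 2024.

\bibitem{fp} O.~Farr\`as and C.~Padr\'o, Ideal hierarchical secret
sharing schemes, \emph{IEEE Trans. Inform. Theory} \textbf{58} (2012),
3273--3286.

\bibitem{frpu} U.~Feige, P.~Raghavan, D.~Peleg, and E.~Upfal,
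Computing with noisy information, \emph{SIAM J. Comput.} \textbf{23}
(1994), 1001--1018.

\bibitem{garg} S.~Garg, A.~Jain, P.~Mukherjee, R.~Sinha, M.~Wang, and
Y.~Zhang, Cryptography with weights: MPC, encryption and signatures,
in: \emph{CRYPTO 2023}.

\bibitem{gs} M.~Grigni and M.~Sipser, Monotone separation of
logarithmic space from logarithmic depth, \emph{J. Comput. System
Sci.} \textbf{50} (1995), 433--437.

\bibitem{kw} M.~Karchmer and A.~Wigderson, Monotone circuits for
connectivity require super-logarithmic depth, \emph{SIAM J. Discrete
Math.} \textbf{3} (1990), 255--265.

\bibitem{span} M.~Karchmer and A.~Wigderson, On span programs, in:
\emph{8th Structure in Complexity Theory Conference}, 1993, 102--111.

\bibitem{mo} S.~Mo, Ideal hierarchical secret sharing and lattice path
matroids, \emph{Des. Codes Cryptogr.} \textbf{91} (2023).

\bibitem{muroga} S.~Muroga, \emph{Threshold Logic and its
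Applications}, Wiley, 1971.

\bibitem{pr} T.~Pitassi and R.~Robere, Lifting Nullstellensatz to
monotone span programs over any field, in: \emph{50th ACM Symposium on
Theory of Computing}, 2018.

\bibitem{shamir} A.~Shamir, How to share a secret, \emph{Comm. ACM}
\textbf{22} (1979), 612--613.

\bibitem{valiant} L.~G.~Valiant, Short monotone formulae for the
majority function, \emph{J. Algorithms} \textbf{5} (1984), 363--366.

\end{thebibliography}

\end{document}
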